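\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}

\title{Triples on the projective line and the Grothendieck--Serre conjecture for locally constant group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
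Let $R$ be a semi-local domain, geometrically regular over a field. We prove that generically isomorphic principal $G$-bundles over $R$ are isomorphic for every smooth group scheme $G$ of finite type that is \'etale locally constant. The group scheme need not be reductive, connected, affine or defined over the field, and the field is arbitrary. The statement becomes false if the \'etale topology is replaced by the flat one. We also prove a relative version over an arbitrary base ring. Both results come from a specialization theorem which holds for every smooth affine group scheme over every semi-local ring.
\end{abstract}

\section{Main results}

Let $k$ be a field and $R$ a $k$-algebra. We call a group scheme, or a group algebraic space, $G$ over $R$ \emph{locally constant} if
\[
G\times_R R'\cong G_0\times_{k'}R'
\]
for some \'etale $k$-algebra $k'$, some smooth $k'$-group $G_0$ of finite type, and some $R\otimes_kk'$-algebra $R'$ that is \'etale and faithfully flat over $R$. Reductive $R$-group schemes are locally constant. So are smooth $k$-groups of finite type and their inner twists over $R$. The conjecture of Grothendieck and Serre predicts that a generically trivial principal bundle under a reductive group scheme over a regular local ring is trivial. Below, a $G$-bundle means a right principal $G$-bundle.

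Panin \cite[Thm.~1.1]{P} considers a reductive group scheme over the semi-local ring of finitely many closed points of a smooth $k$-variety. He proves that a generically trivial bundle is the fibre at $t=0$ of a bundle on the affine line which is trivial away from the zeros of a monic polynomial $h$, with $h(1)$ a unit. This is the geometric step in the proof of the conjecture for rings containing a field \cite{FP,P2}.

Later work went in two directions. Bouthier, \v Cesnavi\v cius and Scavia \cite{BCS} proved that generically trivial bundles are trivial for every smooth group \emph{defined over $k$}. They also showed that this fails for general non-constant groups. For \emph{reductive} group schemes, Liu \cite{Liu} replaced $k$ by a Dedekind ring, after the cases treated in \cite{GL,CF}. We treat group schemes that are neither constant nor reductive.

\begin{thm}\label{Main}
Let $k$ be a field, let $R$ be a Noetherian semi-local domain geometrically regular over $k$, and let $K$ be its fraction field. For every locally constant group $G$ over $R$ the map
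\[
H^1_\et(R,G)\to H^1_\et(K,G)
\]
is injective.
\end{thm}

In particular, \cite[Thm.~1.1]{P} holds for all these groups, with $h=1$. Even for constant $G$, injectivity does not follow formally from the triviality of the kernel proved in \cite{BCS}, because twisting destroys constancy.

Now let $\Lambda$ be any commutative ring, $X$ a smooth affine $\Lambda$-scheme, and $x_1,\dots,x_n$ points of $X$. In the fibre of $X\to\Spec\Lambda$ containing $x_i$, let $\eta_i$ be the generic point of the component through $x_i$. Set
\[
\cO=\cO_{X,\{x_1,\dots,x_n\}},\qquad \cK=\cO_{X,\{\eta_1,\dots,\eta_n\}},\qquad U=\Spec\cO .
\]
The following notion is a weak form of \cite[Thm.~1.2(v)]{P}.

\begin{defn}\label{Equatable}
A smooth affine $X$-group scheme $G$ is \emph{equatable} if there are an affine scheme $Y$, a smooth morphism $(p_U,p_X)\colon Y\to U\times_\Lambda X$, a section $\delta$ of $p_U$ such that $p_X\circ\delta$ is the canonical map, and a group scheme isomorphism $\Phi\colon p_U^*(G_U)\to p_X^*(G)$ with $\delta^*\Phi=\mathrm{id}$.
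\end{defn}

\begin{thm}\label{Relative}
If $G$ is equatable, then $H^1_\et(\cO,G)\to H^1_\et(\cK,G)$ is injective. This applies to every smooth affine group scheme defined over $\Lambda$, to its twists by bundles under smooth affine $\Lambda$-groups acting on it by automorphisms, and to every reductive $X$-group scheme.
\end{thm}

For reductive $G$ and a Dedekind ring $\Lambda$, this and the one-dimensional case \cite{Guo} give back Liu's theorem, which we do not use. Theorems \ref{Main} and \ref{Relative} are deduced from the next result. It has no regularity hypothesis on the ring, and no hypothesis on the group scheme beyond being smooth and affine.

\begin{thm}[Geometric]\label{Geometric}
Let $A$ be a semi-local ring, $G$ a smooth affine $A$-group scheme, and $Y$ a smooth affine $A$-scheme with a section $\delta$. Let $g$ be a function on $Y$ which is non-zero in the local ring of the fibre $Y_\fm$ at $\delta(\fm)$, for each maximal ideal $\fm\subset A$. If a $G$-bundle $\cE$ on $Y$ is trivial on $Y_g$, then $\delta^*\cE$ is trivial.
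\end{thm}

Taking $Y=\A^1_A$ shows that, for any smooth affine $G$, a homotopy as in \cite[Thm.~1.1]{P} exists exactly when the bundle is trivial. When $\Lambda$ is not a field, we do not know whether \'etale local constancy suffices in Theorem \ref{Relative}. We make no claim about general ramified regular rings.

\medskip
\emph{Outline of the proof of Theorem \ref{Geometric}.} One easily reduces to a bundle $\cE$ defined near the zero section of $\P^1_A$ and trivial away from a finite subscheme $Z$. The difficulty is that $\cE$ is undefined on a part of $Z$. We move $Z$ off the zero section by a map that is very close to the identity along this part. Along the moved copy of $Z$ we replace $\cE$ by the trivial bundle. The result is defined on all of $\P^1_A$ and is trivial on the closed fibres, so it is trivial. The move requires a comparison of $\cE$ with its translates, which we get by Noetherian induction on $A$.

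Modifying a bundle along a finite subscheme of $\P^1_A$ is an idea from \cite{FP}. We also use Quillen's dilation trick \cite{Q}, in the fibre product form found in \cite[\S3]{Liu}, and Lindel's choice of a coordinate \cite{Li}. The facts we need about bundles on the line over a field are taken from \cite{BCS}.

Section \ref{SecTriples} introduces triples and states the main theorem about them, which is proved in Sections \ref{SecMoving} and \ref{SecSections}. Section \ref{SecFirst} proves Theorem \ref{Geometric} and the first assertion of Theorem \ref{Relative}. Section \ref{SecEquating} supplies equatable group schemes, and Section \ref{SecSecond} proves Theorem \ref{Main}. Section \ref{SecExample} contains the counterexample for the flat topology.

\section{Triples}\label{SecTriples}

A smooth connected affine group over a field $k$ is \emph{quasi-reductive} if it has no non-trivial normal split unipotent subgroup. We use the following results from \cite[Thms.~1.1.1, 1.3.1, 1.4.1]{BCS}, where $G$ is a smooth affine $k$-group. The first is due to Florence and Gille \cite{FG}.
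\begin{itemize}
\item[(B1)] A generically trivial $G$-bundle over $k[[t]]$ is trivial.
\item[(B2)] If $G^0$ is quasi-reductive, a $G$-bundle on $\P^1_k$ that is trivial at a rational point is induced from $\cO(1)$ by a cocharacter.
\item[(B3)] $G(k((t)))=P(k((t)))\,G(k[[t]])$ for every pseudo-parabolic subgroup $P\subset G^0$. If $G$ is quasi-reductive and has no non-trivial cocharacter, then $G(k((t)))=G(k[[t]])$.
\end{itemize}

\begin{lem}\label{Field}
Let $G$ be a smooth affine group over a field $k$.
\begin{itemize}
\item[\rm(a)] A $G$-bundle on $\P^1_k$ that is trivial at $\infty$ is trivial on every affine open subset on which $\cO(1)$ is trivial.
\item[\rm(b)] There is a split solvable subgroup $B\subset G$ with the following property. Let $\sigma$ be a rational section, regular at $\infty$, of a $G$-bundle on a neighbourhood of $\{0,\infty\}$. Then $\sigma\beta$ is regular at $0$ and $\infty$ for some $\beta\in B(k(t))$.
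\end{itemize}
\end{lem}

\begin{proof}
(a) Let $N$ be the split unipotent radical of $G^0$. By (B2) for $G/N$, the bundle reduces to $N$ on the given open subset. All $N$-bundles on affine schemes are trivial.

(b) We first find $B$ with $G(k((t)))=B(k((t)))G(k[[t]])$, by induction on $\dim G$. By (B3) we may assume that $G$ is connected and has no proper pseudo-parabolic subgroup. If $G$ has a normal split solvable subgroup $N\ne1$, take the preimage of the subgroup found for $G/N$. This works because $N$-bundles over $k[[t]]$ are trivial. Otherwise $G$ is quasi-reductive. Every cocharacter is central modulo the wound group $R_{u,k}(G)$, on which tori act trivially \cite[B.4.4]{CGP}. So every cocharacter is central, hence trivial, and $B=1$ works by (B3).

By (B1) there is now $\beta_0\in B(k((t)))$ such that $\sigma\beta_0$ is regular at $0$. As a scheme, $B$ is open in an affine space. By weak approximation we can choose $\beta\in B(k(t))$ that lies in $\beta_0B(k[[t]])$ and is regular at $\infty$.
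\end{proof}

From here to the end of Section \ref{SecSections}, $A$ is a Noetherian semi-local ring with Jacobson radical $\fr$, and $G$ is a smooth affine $A$-group scheme. For the residue field $k$ of each maximal ideal we fix $B_k\subset G_k$ as in Lemma \ref{Field}(b). The closed points of the zero section of $\P^1_A$ are called the \emph{origins}.

\begin{defn}
A \emph{triple} $(Z,\cE,\sigma)$ over $A$ consists of
\begin{itemize}
\item[(i)] a closed subscheme $Z\subset\P^1_A$ that contains the origins and is disjoint from the sections $1$ and $\infty$ (so $Z$ is finite over $A$);
\item[(ii)] a $G$-bundle $\cE$ on an open subset $W$ containing $\P^1_A-Z$ and the zero section;
\item[(iii)] a section $\sigma$ of $\cE$ over $\P^1_A-Z$.
\end{itemize}
We write $\cO_{Z,0}$ for the semi-local ring of $Z$ at the origins.
\end{defn}

\begin{defn}
An $A$-algebra $A_1$ is \emph{residually trivial} if it is Noetherian and semi-local with Jacobson radical $\fr A_1$, and $A_1/\fr A_1=A/\fr$. Let $a\in\{1,\infty\}$. An \emph{$a$-section} of a triple over such an algebra is a section $\tau$ of $\cE$ over an open subset of $W_{A_1}$ containing the sections $0$ and $a$, such that at the generic point of each closed fibre
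\[
\tau=\sigma\beta\quad\text{with }\beta\in B_k(k(t)).
\]
\end{defn}

\begin{rem}\label{Symmetry}
The involution $t\mapsto t/(t-1)$ takes triples to triples and exchanges $1$-sections with $\infty$-sections.
\end{rem}

\begin{thm}\label{Triples}
Every triple with $Z$ flat over $A$ has an $\infty$-section over $A$.
\end{thm}

We will glue bundles over elementary distinguished (Nisnevich) squares without further comment. Two more tools are needed. The first is well known for reductive groups; see \cite[Prop.~3.1]{CF}.

\begin{lem}\label{Rigidity}
Let $\cF$ be a $G$-bundle on $\P^1_A$ that is trivial on the closed fibres. Then every section of $\cF$ along $\infty$ extends uniquely to $\P^1_A$.
\end{lem}

\begin{proof}
Since $G$ is affine, $G(\P^1_{A'})=G(A')$ for every $A$-algebra $A'$. This gives uniqueness after any base change. It also shows that any global section can be adjusted to take the prescribed value at $\infty$. Sections exist modulo every $\fr^n$, because $G$ is smooth and the obstructions lie in
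$H^1(\P^1_{A/\fr},\cO)\otimes\mathrm{Lie}(G)\otimes\fr^n/\fr^{n+1}=0$.
The normalized sections are compatible, so they algebraize over the $\fr$-adic completion of $A$ \cite[5.4.1]{EGA}. By uniqueness the resulting section descends to $A$.
\end{proof}

\begin{lem}\label{Dilation}
Let $S$ be a ring, $b\in S$, and let $C$ be an \'etale $S_b[u]$-algebra with $C/uC=S_b$. Using evaluation at $u=0$, set
\[
S^\dagger=S\times_{S_b}S_b[u],\qquad C^\dagger=S\times_{S_b}C .
\]
\begin{itemize}
\item[\rm(i)] $S^\dagger$ is the direct limit of the polynomial rings $S[v_N]$, where $v_N=bv_{N+1}$ and $u=b^Nv_N$.
\item[\rm(ii)] $C^\dagger$ is \'etale over $S^\dagger$. Moreover, $C^\dagger_b=C$ and $C^\dagger/bC^\dagger=S/bS$.
\item[\rm(iii)] These constructions commute with localization of $S$. A section of an affine $C^\dagger$-scheme is the same as a pair of sections over $S$ and $C$ that agree over $S_b$.
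\end{itemize}
\end{lem}

\begin{proof}
We have $S^\dagger=S\oplus uS_b[u]$ and $C^\dagger=S\oplus uC$. This gives everything except \'etaleness, which is Milnor patching for \'etale algebras \cite[Tag 08KQ]{St}.
\end{proof}

\section{Moving the finite subscheme}\label{SecMoving}

\begin{prop}\label{Moving}
Let $(Z,\cE,\sigma)$ be a triple over $A$. Let $J$ be an ideal such that $(A,J)$ is a henselian pair; $J=0$ is allowed. Suppose that the triple has a $1$-section $\tau$ over a residually trivial algebra $A_1$, and that there is an $A$-algebra homomorphism
\[
A_1\to\cO_{Z,0}/J\cO_{Z,0}.
\]
Then the triple has an $\infty$-section over $A$.
\end{prop}

\begin{proof}
Remove from $W$ all closed points of $Z$ other than the origins. On each closed fibre write $\tau=\sigma\beta$. Note that $\beta$ is regular at $t=1$, since $\tau$ and $\sigma$ are.

\emph{Step 1: comparing $\cE$ with its translates.}
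Let $O=A[t]_{1+(t)}$ be the semi-local ring of $\A^1_A$ at the origins. Let $T\subset\A^1_A$ be the scheme-theoretic union of $Z_{A/J}$ and $\A^1_{A/\fr}$, and let $T_O$ be its restriction to $\Spec O$. The given homomorphism and the map $A_1\to A/\fr$ agree on the intersection of the two pieces of $T_O$, because $A\to A_1/\fr A_1$ is surjective. They therefore define a morphism $T_O\to\Spec A_1$, along which we pull back $\tau$.

Choose $q\in O[u]$ with $q(0)=q(1)=1$ such that $t+u$ maps $P=\Spec O[u]_q$ into $W$ and maps $P_T=P\times_OT_O$ into the domain of $\tau$. This is possible because the closed set to be avoided misses the closed points of the sections $u=0$ and $u=1$, and hence misses these sections.

The smooth affine $P$-scheme $\Isom(t^*\cE,(t+u)^*\cE)$ has the identity section over $\{u=0\}$ and the section $\tau(t)\mapsto\tau(t+u)$ over $P_T$. They agree on the intersection. By \cite[Tag 07M7]{St}, they extend to an isomorphism
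\[
\iota\colon t^*\cE\to(t+u)^*\cE
\]
over an affine \'etale $P$-scheme $V$ which is isomorphic to $P$ over $\{u=0\}\cup P_T$.

Spread $q$, $V$ and $\iota$ out from $O$ to $A[t]_b$, where $b(0)=1$ and $\Spec A[t]_b\subset W$. Thus $V=\Spec C$ is \'etale over $A[t]_b[u]_q$, and this map is an isomorphism over $\{u=0\}$ and over $T$. The polynomial $b$ vanishes on $\P^1_A-W$. In particular it vanishes at all closed points of $Z$ other than the origins.

\emph{Step 2: extending across $b=0$.}
Apply Lemma \ref{Dilation} with $S=A[t]$. The map $\Spec C^\dagger\to\Spec S^\dagger_q$ is \'etale. It is an isomorphism over $T$, since this holds both where $b\ne0$ and where $b=0$. The function $t+u$ maps $t^{-1}(W)\subset\Spec C^\dagger$ into $W$, because $u$ vanishes where $b$ does. By part (iii) of the lemma, applied over principal open subsets of $W\cap\A^1_A$, the isomorphism $\iota$ extends to $t^{-1}(W)$.

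By part (i), these data and properties descend to $A[t][v_N]$ for all large $N$. Take $N\ge2$ so large that, in addition, the following hold for every $c\in A[t]$:
\begin{itemize}
\item[(1)] $q(b^Nc)$ belongs to $1+bA[t]$;
\item[(2)] on each closed fibre, $\beta(t+b^Nc)\beta(t)^{-1}$ is regular at the zeros of $b$.
\end{itemize}
For (2), embed $B_k$ in a general linear group. At a zero of $b$, the order of $\beta(t+b^Nc)-\beta(t)$ tends to infinity with $N$, uniformly in $c$.

Choose $c$ with $b^Nc\equiv1\pmod{t^2}$, substitute $v_N=c$, and put
\[
\theta=t+b^Nc .
\]
We obtain an affine \'etale morphism $t\colon\Gamma\to\A^1_A$ and an isomorphism $\iota\colon t^*\cE\to\theta^*\cE$ over $t^{-1}(W)$. Over $T$, this morphism is the inclusion of the open set $\{q(b^Nc)\ne0\}$. By (1) and the equality $q(1)=1$, this open set contains $Z_{A/J}$. Since $Z$ is finite over $A$ and $(A,J)$ is henselian, the inclusion $Z_{A/J}\subset\Gamma$ lifts to a section of $\Gamma$ over $Z$. We use it to regard $Z$ as a closed subscheme of $\Gamma$.

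\emph{Step 3: a bundle on all of $\P^1_A$.}
We have $\theta\equiv1+t\pmod{t^2}$ and $\theta\equiv t\pmod{b^2}$. So $\theta$ is \'etale along $Z$. On a closed fibre of $Z$, it sends the origin to $1\notin Z$, and it fixes the other points together with their residue fields. By Nakayama's lemma, $\theta$ maps $Z$ isomorphically onto a closed subscheme $Z'\subset\P^1_A$. This subscheme misses the sections $0$ and $\infty$. It contains $Z\cap\{b=0\}$, so
\[
\P^1_A-Z'\subset W .
\]
Shrink $\Gamma$ around $Z$ so that $\theta$ is \'etale and $t^{-1}(Z)=Z=\theta^{-1}(Z')$. Then $\theta\colon\Gamma\to\P^1_A$ and $\P^1_A-Z'$ form an elementary distinguished square. On $\Gamma-Z$ the bundle $\theta^*\cE$ has the section $\iota(t^*\sigma)$. Use it to glue $\cE|_{\P^1_A-Z'}$ to the trivial bundle on $\Gamma$, and call the result $\cF$.

\emph{Step 4: the closed fibres.}
Fix a closed fibre $\P^1_k$ and view $\sigma$ as a rational section of $\cF_k$. By the choice of $\iota$ on $P_T$, at the generic point of $\Gamma_k$ we have
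\begin{equation}\label{Cocycle}
\iota(t^*\sigma)=\theta^*\sigma\cdot\beta(\theta)\beta(t)^{-1}.\tag{$*$}
\end{equation}
The left side is a regular section of $\theta^*\cF_k$. By (2), $\sigma$ is therefore a regular section of $\cF_k$ away from $0$ and $1$. At $0$ the section $\sigma\beta$ is regular. At $1$, formula \eqref{Cocycle} gives a regular section on the \'etale neighbourhood $\theta\colon(\Gamma_k,0)\to(\P^1_k,1)$. Hence the closure of $\sigma B_k$ in $\cF_k$ is a $B_k$-bundle $\mathcal B$.

Let $\chi$ be a character of $B_k$. In the associated line bundle, $\sigma$ has order $-\ord_0\chi(\beta)$ at $0$. It has order $\ord_0\chi(\beta)$ at $1$, by \eqref{Cocycle} and the regularity of $\beta$ at $1$. So this line bundle has degree zero. It follows that $\mathcal B$ reduces to the split unipotent radical of $B_k$. Since $H^1(\P^1_k,\cO)=0$, the bundle $\mathcal B$ is trivial.

By Lemma \ref{Rigidity}, $\cF$ has a section equal to $\sigma$ along $\infty$. By uniqueness, this section lies in $\mathcal B$ on each closed fibre. Its restriction to $\P^1_A-Z'$ is an $\infty$-section of the triple.
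\end{proof}

\section{Triples and their sections}\label{SecSections}

We apply Proposition \ref{Moving} twice: first to pass from $A/f$ to the henselization of $A$ along $f$, and then to pass from the henselization to $A$.

\begin{proof}[Proof of Theorem \ref{Triples}]
If $\fr=0$, use Lemma \ref{Field}(b). Otherwise, by Noetherian induction, we may assume that the triple has an $\infty$-section over $A/\mathfrak a$ for every non-zero ideal $\mathfrak a\subset\fr$.

\emph{Step 1: the choice of $f$.}
Choose an affine open subset $\Spec S\subset W$ that contains the sections $0,1,\infty$ and on which $\cO(1)$ is trivial. We claim that $\cE$ is trivial over $S_f$ for some non-zero $f\in\fr$. If $A$ is not reduced, take $f$ nilpotent. Suppose $A$ is reduced. Over each generic point of $\Spec A$, use $\sigma$ to extend $\cE$ to the whole projective line, and apply Lemma \ref{Field}(a). It follows that $\cE$ is trivial over $S_{f_1}$ for some non-zero-divisor $f_1\in A$. Let $f$ be the product of $f_1$ and a non-zero element of $\fr$.

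\emph{Step 2: small changes of the coordinate.}
Let $O_3$ be the semi-local ring of $\P^1_A$ at the closed points of the three sections. For $N\ge1$ and $c\in O_3$, the translation action of $\Ga$ on $\P^1$ defines a map
\[
\psi=t+f^Nc\colon\Spec O_3\to\Spec O_3,
\]
which is the identity modulo $f$. We claim that, for a suitable $N$ and every $c$, there is an isomorphism $\cE\cong\psi^*\cE$ over $O_3$ that is the identity modulo $f$.

Choose $q\in1+uS_f[u]$ such that $t+u$ maps the spectrum of $C=S_f[u]_q$ into $\Spec S_f$. A section $e$ of $\cE$ over $S_f$ gives the isomorphism $e(t)\mapsto e(t+u)$ over $C$. It is the identity for $u=0$. By Lemma \ref{Dilation}, it extends to $C^\dagger=S^\dagger_q$. For large $N$ it then descends to $S[v]_q$, where $u=f^{N-1}v$ and $q\in1+vS[v]$, and it is the identity for $v=0$. The substitution $v=fc$ proves the claim. Fix this $N$.

\emph{Step 3: the henselization.}
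Let $A^h$ be the henselization of $A$ along $(f)$. There is an $\infty$-section over $A/f=A^h/f$. Apply Proposition \ref{Moving} and Remark \ref{Symmetry} over $A^h$, with $J=(f)$ and $A_1=A/f$. We get a $1$-section over $A^h$. It is defined over an \'etale $A$-algebra $A'$ with $A'/f=A/f$.

By Zariski's main theorem, $\Spec A'$ is open in the spectrum of a finite $A$-algebra $F_0$. Then $F_0/f^N=A/f^N\times F_0'$. Let $F=F_0[w]/(p)$, where $p$ is a monic cubic polynomial lifting
\[
\bigl(w(w^2-w+1),\ w^3-w+1\bigr).
\]
We have $F/f^N=A/f^N\times F'$, where $w=0$ in the first factor and $w(w-1)$ is a unit in $F'$. Now let $A_1$ be the semi-localization of $F$ at the maximal ideals of the first factor. It is a localization of an \'etale $A'$-algebra. It is flat and residually trivial over $A$, and the triple has a $1$-section $\tau$ over it.

\emph{Step 4: a new triple.}
Write $Z=\Spec A[z]$, where $z$ is the image of $t$, and put $F_Z=F\otimes_AA[z]$. Choose $y\in F_Z$ lifting
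\[
(z,w)\in A[z]/f^N\times(F'\otimes_AA[z]).
\]
Let $Z_1$ be the scheme-theoretic image of the finite morphism $y\colon\Spec F_Z\to\P^1_A$. It misses the sections $1$ and $\infty$. The points of $\Spec F_Z$ over the origins are exactly the origins of $Z$ in the first factor. Let $Q$ be the semi-local ring of $F_Z$ at these points. It is a localization of $A_1\otimes_AA[z]$, so it is flat over $A$, and $Q/f=\cO_{Z,0}/f$. The map $y^*\colon O_3\to Q$ is finite and is surjective modulo $f$. Hence it is surjective, and
\[
\cO_{Z_1,0}=Q\quad\text{is an $A_1$-algebra.}
\]

Choose $c\in O_3$ with $z-y=f^Ny^*(c)$ in $Q$, and put $\psi=t+f^Nc$. Then $\psi\circ y=z$. So $\Spec Q\subset\psi^{-1}(Z)$ as closed subschemes of $\Spec O_3$. They agree modulo $f$, and $Q$ is flat over $A$. By Nakayama's lemma they are equal.

Thus $\psi^*\sigma$ trivializes $\psi^*\cE$ away from $Z_1$. Spread out to a neighbourhood of the three sections and glue to the trivial bundle on $\P^1_A-Z_1$. This gives a triple with finite subscheme $Z_1$. Since $\psi$ is the identity on the closed fibres, $\psi^*\tau$ is a $1$-section of this triple over $A_1$. Proposition \ref{Moving} with $J=0$ gives an $\infty$-section of it over $A$. The isomorphism of Step 2 is the identity on the closed fibres, so it carries this section to an $\infty$-section of $(Z,\cE,\sigma)$.
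\end{proof}

\section{First application: an arbitrary base ring}\label{SecFirst}

\begin{proof}[Proof of Theorem \ref{Geometric}]
All the data descend to a finitely generated subring of $A$, semi-localized at the contractions of the maximal ideals of $A$. So we may assume that $A$ is Noetherian, and also that $\Spec A$ is connected.

After shrinking $Y$ around $\delta$, there is an \'etale map $Y\to\A^d_A$ taking $\delta$ to $0$. On each closed fibre, $g$ expands at $\delta$ as a non-zero power series. Choose positive weights $m_1,\dots,m_d$ for which this series has exactly one monomial of least weight. Then $g(t^{m_1},\dots,t^{m_d})\ne0$. By the Chinese remainder theorem, these curves in the closed fibres lift to a map $\A^1_A\to\A^d_A$ taking $0$ to $0$.

Let $C=Y\times_{\A^d}\A^1$, and let $s$ be its section $(\delta,0)$. After shrinking $C$ to an affine neighbourhood of $s$, we have $s=\{t=0\}$, and $Z_C=\{tg=0\}$ is quasi-finite over $A$. The pull-back of $\cE$ to $C$ is trivial away from $Z_C$.

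By Zariski's main theorem, $Z_C$ is open in a finite $A$-scheme $\bar Z$. The subscheme $\{t^2=0\}$ of $Z_C$ is finite over $A$, so it is closed in $\bar Z$. Choose a function $y$ on $\bar Z$ that equals $t$ on this subscheme and equals $1$ at the closed points outside it. The zero scheme of $y$ is $s$. By Nakayama's lemma, the finite map $y\colon\bar Z\to\A^1_A$ is a closed embedding over a neighbourhood $W$ of the zero section. Its image lies in $\{h=0\}$ for a monic polynomial $h$ with $h(0)=0$.

Extend $y|_{Z_C}$ to a function on $C$ congruent to $t$ modulo $t^2$. This function is \'etale along $s$. After shrinking $W$ and $C$, we obtain an \'etale map $y\colon C\to W$ and a closed subscheme $Z^\circ\subset W$ with
\[
y^{-1}(Z^\circ)=Z_C\xrightarrow{\ \sim\ }Z^\circ .
\]
Glue $\cE|_C$ to the trivial bundle on $W-Z^\circ$, and then to the trivial bundle on $\P^1_A-\{h=0\}$. The resulting bundle restricts to $\delta^*\cE$ on the zero section. Finally, pull back along the finite flat map $t\mapsto t^2/(t-1)$, which fixes $0$ and sends $1$ and $\infty$ to $\infty$. We get a triple whose finite subscheme is flat over $A$. By Theorem \ref{Triples}, $\delta^*\cE$ is trivial.
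\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{Relative}]
Shrinking $X$ to an affine neighbourhood of $U$ preserves equatability. So we may assume that the bundles in question are defined on $X$.

Let $E$ be trivial over $\cK$. Then it is trivial on $X_g$ for some $g$ vanishing at no $\eta_i$. Take $Y$, $\delta$ and $\Phi$ as in Definition \ref{Equatable}, and regard $p_X^*E$ as a $G_U$-bundle through $\Phi$. By flatness, the generic point of the component of $p_U^{-1}(x_i)$ through $\delta(x_i)$ maps to $\eta_i$. Hence Theorem \ref{Geometric} applies to the function $p_X^*g$. It shows that $\delta^*p_X^*E=E|_U$ is trivial.

Now let $E_1$ and $E_2$ be isomorphic over $\cK$. The smooth affine $Y$-scheme $\Isom(p_U^*E_1,p_X^*E_1)$, with the identity section over $\delta$, shows that $\Aut(E_1)$ is equatable. By the previous paragraph, the $\Aut(E_1)$-bundle $\Isom(E_1,E_2)$ is trivial over $U$.
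\end{proof}

\section{Equating group schemes}\label{SecEquating}

Parts (a) and (b) of the next result complete the proof of Theorem \ref{Relative}. Part (b) is standard; compare \cite[\S3]{P}.

\begin{prop}\label{Equating}
An $X$-group scheme $G$ is equatable in each of the following cases:
\begin{itemize}
\item[\rm(a)] $G$ is the twist of a smooth affine $\Lambda$-group $G_0$ by an $H$-bundle $\mathcal P$ on $X$, where $H$ is a smooth affine $\Lambda$-group acting on $G_0$ by automorphisms;
\item[\rm(b)] $G$ is reductive;
\item[\rm(c)] $\Lambda=k$ is a field, and $G$ is locally constant with $G_0$ quasi-reductive.
\end{itemize}
\end{prop}

In case (c) the full automorphism functor need not be a smooth scheme. We restrict it to smooth test schemes.

\begin{lem}\label{AutLemma}
Let $G_0$ be a quasi-reductive group over a separably closed field $k$. On the category of smooth $k$-schemes, the functor $S\mapsto\Aut_S(G_0\times S)$ is represented by a disjoint union of smooth affine $k$-schemes.
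\end{lem}

\begin{proof}
Let $T$ be a maximal torus, $C$ its centralizer, and $D=C/T$. The group $R_{u,k}(G_0)$ is wound, and the image of $C$ modulo this group is commutative and pseudo-reductive \cite[B.3.4, 1.2.4]{CGP}. So $C$ contains no $\Ga$. The preimage in $C$ of a subgroup $\Ga\subset D$ would be split solvable, hence isomorphic to $T\times\Ga$. Therefore the unipotent group $D$ is wound.

Rosengarten \cite[\S1]{R} proved the following. The functor of morphisms from a geometrically reduced scheme of finite type to a wound unipotent group, restricted to geometrically reduced schemes, is represented by a smooth group of finite type. So all automorphisms of $D$ belong to one family of finite type. In particular, they act locally finitely on $k[D]$.

Let $\Delta$ be the group of automorphisms of $G_0$ that are the identity on $T$. Over $\bar k$ there is a $\Delta$-equivariant decomposition $C=T\times D$, so $\Delta$ acts locally finitely on $k[C]$. Choose a cocharacter $\lambda$ of $T$ with centralizer $C$. The weight spaces of $\lambda$ in $k[U(\pm\lambda)]$ are finite-dimensional and $\Delta$-stable. Since $U(-\lambda)\times C\times U(\lambda)$ is open in $G_0$ \cite[2.1.8]{CGP}, the group $\Delta$ acts locally finitely on $k[G_0]$. The same then holds for
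\[
\Pi=\mathrm{Inn}(G_0(k))\cdot\Delta .
\]
Choose a finite-dimensional $\Pi$-stable subspace $M$ generating the algebra $k[G_0]$. The Zariski closure $H$ of $\Pi$ in $\mathrm{GL}(M)$ is a smooth affine group acting faithfully on $G_0$ by automorphisms.

Let $\alpha$ be an automorphism of $G_0\times S$, with $S$ smooth and connected, and let $s_0\in S(k)$. Transporters between homomorphisms from a torus to a smooth affine group are smooth \cite[Exp.~XI, \S5]{SGA3}. Since $S$ is geometrically connected and $k$ is separably closed, the restrictions $\alpha_s|_T$ for $s\in S(k)$ are all $G_0(k)$-conjugate. This means that $\alpha_{s_0}^{-1}\alpha_s\in\Pi$. As $S(k)$ is schematically dense, $\alpha_{s_0}^{-1}\alpha$ preserves $M$ and comes from a unique morphism $S\to H$. Applying this to the components of $H$ gives $H(k)=\Pi$. So the functor is represented by a disjoint union of copies of $H$, indexed by $\Aut_k(G_0)/\Pi$.
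\end{proof}

\begin{proof}[Proof of Proposition \ref{Equating}]
It suffices to find a smooth algebraic space $I$ over $X\times_\Lambda X$ with three properties. It is \'etale locally on the base a disjoint union of affine schemes. It carries an isomorphism $\mathrm{pr}_1^*G\cong\mathrm{pr}_2^*G$. It has a section over the diagonal on which this isomorphism is the identity. Indeed, a quasi-compact open neighbourhood of the section is then a quasi-affine scheme. Choose an affine open subset of it containing the images of $x_1,\dots,x_n$, and let $Y$ be its base change to $U\times_\Lambda X$.

In case (a), take $I=\Isom_H(\mathrm{pr}_1^*\mathcal P,\mathrm{pr}_2^*\mathcal P)$. In case (b), take $I=\Isom(\mathrm{pr}_1^*G,\mathrm{pr}_2^*G)$; see \cite[Exp.~XXIV, \S1]{SGA3}.

In case (c), first consider two quasi-reductive groups over a finite separable extension $k'$ of $k$. By Lemma \ref{AutLemma} and Galois descent, their isomorphism functor on smooth $k'$-schemes is represented by a disjoint union of smooth affine schemes. The descent is effective because each component, with its universal family, is defined over a finite extension. Now consider $\Isom(\mathrm{pr}_1^*G,\mathrm{pr}_2^*G)$ on the category of $k$-smooth schemes mapping to $X\times X$. \'Etale locally on $X\times X$, it is represented by the product of the base with such a union. By Yoneda's lemma these local schemes glue to an algebraic space $I$. Since $X$ is $k$-smooth, the identity of $G$ gives the required section.
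\end{proof}

\section{Second application: locally constant group schemes}\label{SecSecond}

\begin{lem}\label{Vector}
Let $R$ contain a field, and let $V$ be an $R$-group scheme that is \'etale locally isomorphic to $\Ga^m$. Then $H^1_\et(R,V)=0$.
\end{lem}

\begin{proof}
In characteristic zero, $V$ is the vector bundle $\mathrm{Lie}(V)$. In characteristic $p$, let $M$ be the sheaf $\mathcal Hom(\Ga,V)$ on the small \'etale site, with scalars acting by precomposition. Locally, its sections are $m$-tuples of additive polynomials $\mu(u)$. So $M$ is locally a direct sum of direct images of the structure sheaf under powers of Frobenius. In particular it is quasi-coherent. The sequence
\[
0\to M\xrightarrow{\ \mu\mapsto\mu(u^p-u)\ }M\xrightarrow{\ \mu\mapsto\mu(1)\ }V\to0
\]
is exact, as one checks locally using $u^{p^j}-u=\sum_{i<j}(u^p-u)^{p^i}$. The lemma follows from $H^1_\et(R,M)=H^2_\et(R,M)=0$.
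\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Inner twists of $G$ are locally constant. So it suffices to prove that a generically trivial $G$-bundle $E$ is trivial. By Popescu's theorem \cite[Tag 07GC]{St}, we may assume that $R$ is the semi-local ring of finitely many points on a smooth irreducible affine $k$-scheme $X$. We may also assume that $G$ and $E$ are defined on $X$ and that $G$ is locally constant there.

We will use the following observation. Suppose a smooth closed subgroup of $G_0$ is defined by a rule compatible with isomorphisms and with separable algebraic field extensions. Isomorphisms of constant groups over smooth $k^{\rm sep}$-schemes respect these subgroups, because rational points are schematically dense. So the subgroups descend to a locally constant normal subgroup of $G$, and the quotient is locally constant.

Let $L\subset G$ arise in this way from the largest smooth connected affine subgroup $L_0\subset G_0$. The identity component of $G_0/L_0$ is a pseudo-abelian variety \cite{T}. A rational map from a smooth scheme to a pseudo-abelian variety is everywhere defined; see \cite[\S1.1]{BCS}. Hence the image in $E/L$ of a generic section of $E$ extends uniquely, first \'etale locally and then over $X$. The preimage of this extension is a generically trivial $L$-bundle inducing $E$. So we may assume that $G$ is affine with connected fibres.

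We now use induction on the relative dimension of $G$. Let $N_0$ be the split unipotent radical of $G_0$. If $N_0=1$, apply Proposition \ref{Equating}(c) and Theorem \ref{Relative}. Otherwise, let $V_0$ be the subgroup generated over $k^{\rm sep}$ by all copies of $\Ga$ that are central in $N_0$. It is non-trivial by \cite[B.3.2]{CGP}. Over $k^{\rm sep}$ it is a quotient of a vector group, and hence is a vector group. Let $V\subset G$ be the corresponding subgroup. By induction $E/V$ is trivial over $R$, so $E$ is induced from a $V$-bundle over $R$. That bundle is trivial by Lemma \ref{Vector}.
\end{proof}

\section{The limits of Theorem \ref{Main}}\label{SecExample}

Smoothness cannot be dropped, even for constant groups \cite[Examples 7.2]{FG}. Counterexamples with non-constant groups are given in \cite{BCS}. The following explicit one shows that local constancy for the flat topology is not enough, even over an algebraically closed field.

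\begin{prop}
Let $k$ be algebraically closed of characteristic $p>2$, let $R=k[s]_{(s)}$, and set
\[
G=\{y^p=x+s^{p^2+1}x^p\}\subset\mathbb G_{a,R}^2,\qquad
E=\{y^p=x+s^{p^2+1}x^p-s\}.
\]
Then $G$ is smooth and becomes isomorphic to $\Ga$ over $R[s^{1/p}]$. The $G$-bundle $E$ is generically trivial but not trivial.
\end{prop}

\begin{proof}
If $\alpha^p=s^{p^2+1}$, then $w=y-\alpha x$ identifies $G$ with $\Ga$, since $x=w^p$. The bundle $E$ has the generic section $(x,y)=(s^{-p},s^{-1})$.

Suppose $E$ has an $R$-point. Subtracting it from the generic section gives $(x,y)\in G(k(s))$, where $x$ has a pole of order exactly $p$ at $s=0$. Differentiating the equation of $G$ gives
\[
x'=-s^{p^2}x^p .
\]
A pole of order $n\ge1$ at a non-zero point of $\A^1$ would force $np\le n+1$, which is impossible. So $x$ has no other finite pole, and $\deg x\ge-p$. But then $p^2+p\deg x>\deg x-1\ge\deg x'$, a contradiction.
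\end{proof}

By Theorem \ref{Geometric}, this bundle admits no homotopy as in \cite[Thm.~1.1]{P} either.

\end{document}
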